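\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\FS}{\omega_{\rm FS}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\title[The collapsing of hyper-K\"ahler manifolds]{The collapsing of compact hyper-K\"ahler manifolds in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Gromov-Hausdorff limits of collapsing sequences of irreducible hyper-K\"ahler manifolds of real dimension $4n$ and unit diameter. We show that the limit has dimension at most $n$, exactly $2n$, or exactly $3n$, according as the number of independent integral cohomology classes of degree two and bounded size is $0$, $1$ or $3$. A limit of dimension $2n$ is homeomorphic to a normal projective variety, and a limit of dimension $3n$ is a flat orbifold. This extends to every $n$ the trichotomy of Sun and Zhang for the $K3$ surface. The main tool is an energy estimate for Lagrangian fibrations which is uniform on the whole moduli space.
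\end{abstract}

\section{Introduction}
A basic question on Ricci-flat manifolds is what remains of them when the volume tends to zero and the diameter is fixed. For the $K3$ surface the answer is known. Gross and Wilson \cite{GW}, Foscolo \cite{Fos}, and Hein, Sun, Viaclovsky and Zhang \cite{HSVZ} constructed metrics collapsing to a $2$-sphere, to a flat orbifold $T^3/\{\pm1\}$, and to an interval. Sun and Zhang \cite{SZ} proved that there are no other limits. Ouyang and Tian \cite{OT} proved the conjecture of Odaka and Oshima \cite{OO} that the periods determine the limit. Hattori \cite{Hat} showed that the maps realizing Foscolo's collapsing almost attain a cohomological lower bound for the energy, of the kind introduced by Lichnerowicz \cite{Lic}.

Much less is known in real dimension $4n\ge 8$. Gross, Tosatti and Zhang \cite{GTZ} and Tosatti and Zhang \cite{TZ} described the collapsing along a fixed Lagrangian fibration, and the large complex structure limits obtained from it by rotation. These limits have dimension $2n$. Odaka and Oshima stated conjectures in higher dimensions in \cite[Chapter 8]{OO}. The argument of \cite{SZ} rests on the $\varepsilon$-regularity theorem of Cheeger and Tian, which is special to dimension $4$. We know of no earlier result on an arbitrary collapsing sequence when $n\ge2$.

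In this paper we treat arbitrary sequences for all $n$. A \emph{hyper-K\"ahler manifold} means a compact simply connected Riemannian $4n$-manifold with holonomy $Sp(n)$. We measure a class in $H^2(X,\Z)$ by the mean square of its harmonic representative. For a sequence $(X_k,g_k)$, let $\rho$ be the largest number of linearly independent classes in $H^2(X_k,\Z)$ whose size stays bounded as $k\to\infty$. This is well defined after passing to a subsequence. The dimension of a limit space is its rectifiable dimension in the sense of \cite{CN}. Our main result is the following.

\begin{thm}\label{thm main}
Let $(X_k,g_k)$ be hyper-K\"ahler manifolds of real dimension $4n$ in one deformation class, with $\diam(X_k)=1$ and $\vol(X_k)\to0$. Suppose that they converge to $Y$ in the measured Gromov-Hausdorff sense. Then $\rho\in\{0,1,3\}$ and the following hold.
\begin{itemize}
\item[(i)] If $\rho=0$, then $\dim Y\le n$.
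\item[(ii)] If $\rho=1$, then $\dim Y=2n$. Moreover, $Y$ is a non-collapsed limit of K\"ahler metrics of nonnegative Ricci curvature on $\CP^n$, and it is homeomorphic to a normal projective variety of complex dimension $n$.
\item[(iii)] If $\rho=3$, then $Y$ is a flat orbifold $(\R^n\otimes\R^3)/\Gamma$ with its normalized volume measure. The point group of the crystallographic group $\Gamma$ is contained in $O(n)\otimes 1$ and acts irreducibly on $\R^n$.
\end{itemize}
\end{thm}

In particular, no limit has dimension strictly between $n$ and $2n$, between $2n$ and $3n$, or between $3n$ and $4n$. The dimensions $n$, $2n$ and $3n$ all occur (Remark \ref{rem ex}). For $n=1$ we obtain a proof that every $3$-dimensional limit is $T^3/\{\pm1\}$ which uses no curvature estimate. We do not determine which groups $\Gamma$ or which dimensions below $n$ occur.

As in \cite{GW,OO}, we start from a short isotropic class and rotate the complex structure, so that the class defines a Lagrangian fibration $\pi\colon X\to B=\CP^n$. Here we use the recent solutions of the hyper-K\"ahler SYZ conjecture \cite{EM,OAI1} and of the conjecture on the base \cite{OAI2}. These are preprints; the statement we need is Theorem \ref{thm SYZ}.

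The complex structure varies with $k$, and the fibers need not shrink, so the estimates of \cite{GTZ} do not apply. Their replacement is the next result. Let $X^\circ$ be the union of the smooth fibers $F$, let $\mu$ be the normalized volume measure, and let $\bar\omega$ be the average of the K\"ahler form $\omega$ under the translations of the fibers. The base carries its special K\"ahler metric.

\begin{thm}\label{thm energy}
For every Lagrangian fibration $\pi\colon X\to\CP^n$ and every Ricci-flat K\"ahler form $\omega$ on $X$, we have
\[
1\le\frac1{2n}\int_{X^\circ}\tr_\omega\bar\omega\,d\mu\le 1+C\Big(\frac{\vol F}{\vol B}\Big)^{1/n},
\]
where $C$ depends only on the deformation class of $X$.
\end{thm}

The middle term is the energy of the identity map $(X^\circ,\omega)\to(X^\circ,\bar\omega)$ divided by the energy of an isometry. Thus Theorem \ref{thm energy} is an estimate of the type studied in \cite{Hat}. The analogues of the invariants of \cite{Hat} appear in Proposition \ref{prop rank}, where they force the dimension to be $3n$.

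The sections are arranged as follows. Sections \ref{sec triple} and \ref{sec fib} contain the material on periods, limit spaces and Lagrangian fibrations. Section \ref{sec fiber} gives estimates on the fibers, from which Theorem \ref{thm energy} is deduced in Section \ref{sec energy}. We treat shrinking fibers in Section \ref{sec small} and the remaining case in Section \ref{sec long}. Theorem \ref{thm main} is proved in Section \ref{sec proof}.

\section{Hyper-K\"ahler triples and their limits}\label{sec triple}
We fix the deformation class. Positive constants $C,c$ depend only on it; for a sequence they may depend on the sequence, but not on $k$. We write $x\asymp y$ if $cy\le x\le Cy$. Constants $C_X$ may depend on the individual manifold, metric and fibration.

\subsection{Norms on the cohomology}
Let $(\omega_1,\omega_2,\omega_3)$ be the hyper-K\"ahler triple, with $\omega_i=g(I_i\cdot,\cdot)$ and $I_1I_2=I_3$. The lattice $L=H^2(X,\Z)$ has rank $b$ and carries the integral Beauville--Bogomolov--Fujiki form $q$ of signature $(3,b-3)$. The Fujiki relation says that $\int_X\alpha^{2n}$ is a fixed positive multiple of $q(\alpha)^n$; see \cite{Huy}.

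Let $P\subset L_\R$ be the span of the $[\omega_i]$ and put $\kappa:=q(\omega_i)$, so that $\vol(X)\asymp\kappa^n$. Write $\alpha=\alpha^++\alpha^-\in P\oplus P^\perp$ and put
\[
|\alpha|^2:=q(\alpha^+)-q(\alpha^-),\qquad \|\alpha\|:=\kappa^{-1/2}|\alpha|.
\]
The mean square of the harmonic representative of $\alpha$ is $2n\|\alpha\|^2$. Let $m_1\le\dots\le m_b$ be the successive minima of $|\cdot|$ on $L$. Then $\rho$ is the number of $j$ for which $\kappa^{-1/2}m_j$ stays bounded.

Since $|q(\alpha,\beta)|\le|\alpha||\beta|$, the lattice vectors with $|\alpha|<1$ span an isotropic subspace. Also, $q$ embeds $L$ isometrically in its dual lattice, with fixed index. By the transference theorem we obtain
\begin{equation}\label{eq minima}
m_4\ge1,\qquad m_j\,m_{b+1-j}\asymp1 .
\end{equation}
In particular $m_1\le C$, and $\rho\le3$ if $\kappa\to0$. A reduced basis $v_1,\dots,v_b$ of $L$ satisfies $|\sum t_jv_j|\asymp\sum|t_j|m_j$.

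\begin{definition}
The metric is \emph{generic} if any two linearly independent classes in $L$ have linearly independent projections to $P$.
\end{definition}

This excludes countably many proper analytic sets of $3$-planes. By the local Torelli theorem, every hyper-K\"ahler metric is a smooth limit of generic ones. Hence it suffices to prove Theorem \ref{thm main} for generic $g_k$.

\begin{lem}\label{lem short}
If $g_k$ are generic, $\diam(X_k)=1$ and $\kappa\to0$, then $m_1\to0$.
\end{lem}
\begin{proof}
Suppose that $m_1\ge c$ along a subsequence, and rescale so that $\kappa=1$. It suffices to bound the diameter. By \eqref{eq minima}, reduced bases have bounded norm, so they have finitely many Gram matrices for $q$. Hence the planes $P$ stay in a compact set modulo $O(L)$.

Rotate the triples so that $(X_k,I_1)$ has Picard number $0$. The monodromy group has finite index in $O(L)$ \cite{Ver}. So, along a subsequence, there are markings in one component of the moduli space for which the classes $[\omega_i]$ converge. The period map on this component is surjective \cite{Huy}, and it is injective over periods of Picard number $0$ \cite{Ver}. Therefore the $(X_k,I_1)$ are fibers of one Kuranishi family, converging to its central fiber.

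Choose smoothly converging Ricci-flat K\"ahler metrics $\hat g_k$ on these fibers, with the same volume as $g_k$. They have the same volume form as $g_k$, and $\int\tr_{\hat g_k}g_k\,d\mu$ is a bounded intersection number. We conclude as in \cite{Tos}. The $g_k$-distance from a point has bounded $\hat g_k$-energy, hence bounded variance. By the Bishop--Gromov inequality this variance is at least $c\diam(X_k)^2$.
\end{proof}

\subsection{Limit spaces}
We use the following standard facts on closed manifolds with nonnegative Ricci curvature, bounded diameter and normalized measure $\mu$, and on their limits $Y$.

\begin{itemize}
\item[(R1)] The segment inequality holds \cite{CC}. The first nonzero eigenvalue is at least $c$. Normalized eigenfunctions with bounded eigenvalues are uniformly Lipschitz. If $\Delta f$ is a measure, with total variation $|\Delta f|(X)$ in the normalization of $\mu$, then
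\[
\int\Big|f-\int f\,d\mu\Big|d\mu\le C|\Delta f|(X),\qquad \int_{\{|f-t|<s\}}|df|^2d\mu\le s|\Delta f|(X).
\]
\item[(R2)] The spectra converge, and the eigenfunctions converge uniformly and strongly in $W^{1,2}$ \cite{CC,AH}. The dimension of $Y$ is the largest number of eigenfunctions whose gradients are linearly independent on a set of positive measure. Hence $\dim Y\le m$ if the Gram determinant of the gradients of any $m+1$ normalized eigenfunctions on $X_k$ with bounded eigenvalues tends to $0$ in measure.
\item[(R3)] $Y$ is an $\mathrm{RCD}(0,4n)$ space, so Sobolev functions with $|df|\le1$ are $1$-Lipschitz \cite{AGS}. Globally defined harmonic functions with orthonormal gradients split off a Euclidean factor of such a space \cite{Gig}. The dimension does not increase in a pointed limit \cite{Kit}.
\end{itemize}

\section{Lagrangian fibrations}\label{sec fib}
\subsection{Fibrations given by isotropic classes}
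\begin{thm}[\cite{EM,OAI1,OAI2,KV}]\label{thm SYZ}
Let $e$ be a primitive integral nef class with $q(e)=0$ on an irreducible holomorphic symplectic manifold $X$. Then there is a Lagrangian fibration $\pi\colon X\to\CP^n$ with connected fibers such that $\pi^*c_1(\mathcal O(1))=e$.
\end{thm}
The existence of $\pi$ is proved in \cite{EM} and in \cite{OAI1}. The base is identified in \cite{OAI2} for projective $X$, and the general case reduces to this by a deformation which fixes the base \cite[\S3]{Liu}. The class $\pi^*c_1(\mathcal O(1))$ is primitive for every such fibration by \cite{KV}.

Let $g$ be generic and let $e\in L$ be primitive and isotropic. Rotate the triple so that $e^+$ is a positive multiple of $[\omega_1]$. Then $\mathrm{NS}(X,I_1)=\Z e$, so the class of every curve is dual to a positive multiple of $e$. By \cite{Bou}, the K\"ahler cone is the whole positive cone. Hence $e$ is nef and defines a fibration, which we call \emph{the fibration of $e$}.

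\subsection{Averaging along the fibers}
Let $\pi\colon(X,I_1)\to B=\CP^n$ be any Lagrangian fibration and put $e=\pi^*[\FS]$, where $[\FS]=c_1(\mathcal O(1))$. We write $\omega=\omega_1$ and $dd^c=\frac{\ii}{2\pi}\partial\bar\partial$. Let $B^\circ$ be the set of regular values and $F_p$ the fiber over $p\in B^\circ$.

For a real covector $v\in T_p^*B$, define a vector field $\xi_v$ on $F_p$ by $\iota_{\xi_v}\omega_2=\pi^*v$. These fields define a transitive action of $T^*_pB$ on $F_p$, whose stabilizer is a lattice $\Lambda_p$. A flat local section $v$ of $\Lambda\otimes\R$ is the real part of a closed holomorphic $1$-form. Therefore $\xi_v$ preserves $I_1,\omega_2,\omega_3$ and $\mu$, and
\begin{equation}\label{eq div}
\operatorname{div}(I_i\xi_v)=0\qquad(i=1,2,3).
\end{equation}
Indeed, $I_1\xi_v$ preserves $\omega_2$, and $I_2\xi_v$, $I_3\xi_v$ are local gradients of pluriharmonic functions. A bar denotes the average of a tensor under the torus $\Lambda\otimes\R/\Lambda$. Means on a fiber are taken with respect to the Haar measure.

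\begin{lem}\label{lem bar}
Let $\beta$ be a closed real $(1,1)$-form on $X$. Then $\bar\beta=\beta+dd^c\varphi$ on $X^\circ$ for a smooth function $\varphi$ with $\bar\varphi=0$. If $q([\beta],e)=0$, then $\bar\beta$ vanishes on the fibers.
\end{lem}
\begin{proof}
Choose $\varphi$ with $\bar\varphi=0$ so that $\beta'=\beta+dd^c\varphi$ has constant coefficients on each fiber. The closed form $\sigma=\beta'-\bar\beta'$ vanishes on the fibers and has average zero. Its contraction with an invariant lift of a $(1,0)$-vector restricts to a closed $(0,1)$-form of mean zero on the fiber, which must vanish. So $\sigma$ is pulled back from $B^\circ$, and $\sigma=\bar\sigma=0$. Hence $\beta'=\bar\beta'=\bar\beta$.

If $q([\beta],e)=0$, the Fujiki relation gives $\int_F\beta^j\omega^{n-j}=0$ for $j\ge1$. Then $[\beta]|_F=0$ by the Hodge--Riemann relations.
\end{proof}

Define a metric $g_B$ on $B^\circ$ by its dual norm,
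\[
|v|_B^2:=|\xi_v|_{\bar g}^2=\text{the mean of }|\pi^*v|_g^2\text{ on }F_p .
\]
This is the special K\"ahler metric \cite{Fre}. Let $\omega_B$ be its K\"ahler form and $\mu_B$ its normalized volume. The volume form of $g$ is the Liouville form of $\omega_2$. So $\pi_*\mu=\mu_B$ and $\vol(X)=\vol(F)\vol(B)$. By definition, the mean of $\tr_\omega\pi^*\sigma$ on a fiber is $\tr_{\omega_B}\sigma$ for every $(1,1)$-form $\sigma$. In particular, pullback preserves the energy of functions.

Put $a:=q(e,\omega)$ and $A:=\kappa/2a$. The Fujiki relation gives
\begin{equation}\label{eq A}
\int_{B^\circ}\omega_B^n=A^n,\quad \int_X\tr_\omega\pi^*\FS\,d\mu=\frac nA,\quad |e|^2=\frac aA,\quad \|e\|=\frac1{\sqrt2A}.
\end{equation}

Choose $f\in L$ with $d=q(f,e)>0$ minimal. Then $d$ divides the discriminant of $L$. By Lemma \ref{lem bar}, $[\omega]|_F=(a/d)f|_F$, and $\int_Ff^n\le C$ by the Fujiki relation. So $f|_F$ is a polarization of bounded type and $\vol(F)\asymp a^n$.

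Let $d'$ be the largest elementary divisor of this polarization, and put $a':=d'a/d\asymp a$. Call a sublattice $\Lambda'\subset\Lambda_p$ of finite index \emph{principal} if $f$ restricts to $d'$ times a unimodular form on it. Such sublattices exist, and their index and number are bounded. A symplectic basis of $\Lambda'$ gives
\[
T_p^*B=\C^n,\qquad\Lambda'=\Z^n+\tau\Z^n,\qquad |w|_B^2=a'\,{}^t\bar wH^{-1}w,\qquad H:=\operatorname{Im}\tau ,
\]
where the period matrix $\tau$ is locally holomorphic in $p$. At a given point we may take $\tau$ to be Siegel reduced. Then
\begin{equation}\label{eq red}
c\le H_{11}\le\dots\le H_{nn},\qquad |H_{ij}|\le H_{ii},\qquad c\diag(H)\le H\le C\diag(H).
\end{equation}
We write $H[\zeta]={}^t\zeta H\zeta$ and put
\[
T(p):=a^{-1}\diam(F_p,\bar g)^2\asymp H_{nn}.
\]

Write $\mu_B=e^{-h}\FS^n$. The Ricci form of $g_B$, divided by $2\pi$, is
\begin{equation}\label{eq ric}
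\Theta:=-dd^c\log\det H=(n+1)\FS+dd^ch\ \ge0 .
\end{equation}
Since $X$ is compact, $|\pi^*v|_g\le C_X|v|_{\rm FS}$, and so $\omega_B\ge C_X^{-1}\FS$. Hence $h\le C_X$, and $h$ extends to an $(n+1)\FS$-plurisubharmonic (psh) function on $\CP^n$. It also follows that $\omega_B\le C_Xe^{-h}\FS$, which gives
\begin{equation}\label{eq rough}
\omega|_{F_p}\le C_Xe^{-h(p)}\,\bar\omega|_{F_p}.
\end{equation}

\subsection{Smoothing the metric on the base}
\begin{lem}\label{lem eta}
There are K\"ahler forms $\eta_j\in A[\FS]$ on $\CP^n$ with nonnegative Ricci curvature such that $\eta_j\to\omega_B$ in $C^\infty_{\rm loc}(B^\circ)$. For large $j$ we have $\diam(\eta_j)\le C\diam(X)$. In particular $A\le C\diam(X)^2$.
\end{lem}
\begin{proof}
By the openness theorem \cite{Ber}, $e^{-h}\in L^s$ for some $s>1$. Convolution on $PGL(n+1,\C)$ gives smooth $(n+1)\FS$-psh functions $h_j\to h$ in $C^\infty_{\rm loc}(B^\circ)$. By Jensen's inequality, $e^{-h_j}$ is bounded in $L^s$. Let $\eta_j\in A[\FS]$ be Yau's metric with volume form proportional to $e^{-h_j}\FS^n$. Its Ricci curvature is nonnegative.

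The potentials of $\eta_j$ are uniformly bounded \cite{Kol}, so the Chern--Lu inequality gives $\eta_j\ge C_X^{-1}\FS$. The volume forms then bound $\eta_j$ from above locally on $B^\circ$. By Evans--Krylov theory, subsequences converge smoothly on $B^\circ$ to forms $\eta$ with $\eta^n=\omega_B^n$. By \eqref{eq A},
\[
\int\tr_{\omega_B}\eta_j\,d\mu_B=\int\tr_\omega\pi^*\eta_j\,d\mu=n .
\]
Fatou's lemma and the arithmetic-geometric mean inequality give $\eta=\omega_B$.

The same identity bounds by $C$ the energy on $X$ of the pullback of an $\eta_j$-distance function. So its variance for $\mu_B$ is at most $C\diam(X)^2$. The normalized volume of $\eta_j$ tends to $\mu_B$ in total variation. Hence the Bishop--Gromov inequality gives the last two claims.
\end{proof}

\section{Estimates on the fibers}\label{sec fiber}
\subsection{Theta functions}
We first express the shape of the fibers by quasi-psh functions of bounded degree. Let $u_1,\dots,u_n$ be the standard basis of $\Z^n$.

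\begin{lem}\label{lem theta}
There are a constant $c_0>0$, depending only on $n$, and locally Lipschitz functions $K_1,\dots,K_N$ on $B^\circ$, with $N\le C$, such that the following hold.
\begin{itemize}
\item[(i)] $|K_l|\le CT$ and $\sum_lK_l\ge cT-C$.
\item[(ii)] For every reduced $H$ at $p$, each of the numbers $H[u_i]$ and $H[u_i+u_j]$ is within $C\log(2+T)$ of some $c_0K_l(p)$.
\item[(iii)] Each $K_l$ is a difference of two $C\FS$-psh functions on $\CP^n$. For some $1\le C_1\le C$, the function $C_1h-\sum_lK_l$ is $C\FS$-psh.
\end{itemize}
\end{lem}
\begin{proof}
Fix a large even integer $\ell=\ell(n)$. For $w=\tau\zeta+\zeta'$ with $\zeta,\zeta'\in\R^n$, put
\[
K:=-\frac12\log\det H-\log\sum_{\nu\in\ell^{-1}\Z^n/\Z^n}\Big|\sum_{x\in\nu+\Z^n}e^{\pi\ii\ell(\tau[x+\zeta]+2x\cdot\zeta')}\Big|^2 .
\]
Up to a constant, $e^{-K}$ is the Bergman density of the totally symmetric line bundle of level $\ell$ on $\C^n/\Lambda'$. So $K$ does not depend on the symplectic basis. For fixed $\zeta,\zeta'$ the inner sums are holomorphic in $\tau$. Hence $dd^c(-K)\ge-\Theta/2$.

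Let $\tau$ be reduced and let $\zeta_0$ minimize $H[\,\cdot\,]$ on $\zeta+\ell^{-1}\Z^n$. We claim that
\begin{equation}\label{eq K}
K=2\pi\ell H[\zeta_0]+O(\log(2+T)).
\end{equation}
For $x\in\Z^n$, minimality gives $2|{}^t\zeta_0Hx|\le H[x]/\ell$, hence $H[\zeta_0+x]\ge H[\zeta_0]+H[x]/2$. Since $H\ge c$ and $\ell$ is large, the term of $\zeta_0$ is at least twice the sum of the moduli of the other terms in its series. This bounds $K$ from above.

Next, $H[\zeta_0]\le CT$. So at most $CT^{n/2}$ terms have $H[x+\zeta]\le2H[\zeta_0]$. The moduli of the remaining terms add up to at most $Ce^{-\pi\ell H[\zeta_0]}$. This proves \eqref{eq K}.

By \eqref{eq red}, $|{}^tuHx|\le CH[x]$ for $u=u_i$ or $u_i+u_j$ and all $x\in\Z^n$. So there is an integer $N_0=N_0(n)$ such that $\zeta=u/\ell N_0$ is its own minimizer. Let $K_1\le\dots\le K_N$ be the values of $K$ at all $\ell N_0$-torsion points of $T_p^*B/\Lambda'$, for all principal $\Lambda'$. Then \eqref{eq K} gives (ii) and (i), and also $K_l\ge-C\log(2+T)$.

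For $0\le j\le N$ put $G_j=-\sum_{l\le j}K_l-\sum_{l\le N}K_l$. Locally $G_j$ is a maximum of sums of branches of $-K$. So $dd^cG_j\ge-C_1\Theta$ for some $C_1$. Also $G_j\le C\log(2+T)-cT+C\le C$. By \eqref{eq ric}, $G_j+C_1h$ is $C\FS$-psh and bounded above on $B^\circ$, so it extends to $\CP^n$. Since $K_j=G_{j-1}-G_j$, we obtain (iii).
\end{proof}

By (iii) and \eqref{eq A}, we have
\begin{equation}\label{eq TV}
|\Delta\pi^*K_l|(X)\le C/A .
\end{equation}

\subsection{Potentials on a fiber}
\begin{lem}\label{lem osc}
Let $M\ge2$, and let $\psi$ be a smooth function on $F_p$ with $0\le\bar\omega+dd^c\psi\le M\bar\omega$ on $F_p$. Then $\operatorname{osc}\psi\le Ca(T+\log M)$.
\end{lem}
\begin{proof}
Lift $\psi$ to $\C^n$, with coordinates $w=x+\ii y$ and $\tau$ reduced. Divide it by a constant comparable to $a$, so that $\psi+H^{-1}[y]$ is psh. The Euclidean Laplacian of this function is at most $CM$.

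Put $V(y)=\max_x\psi(x+\ii y)$. Then $V$ is $H\Z^n$-periodic, and $V+H^{-1}[y]$ is convex. Compare its tangent plane at $y$ with its values at $y\pm Hu_i$. This gives $|(H\nabla V)_i|\le H_{ii}$ almost everywhere. By \eqref{eq red}, the matrix $\diag(H)^{-1}H$ has bounded entries and determinant at least $c$. Hence $|\nabla V|\le C$, and periodicity gives $\operatorname{osc}V\le CT$.

Fix $w_0=x_0+\ii y_0$ and consider the psh function $\psi+H^{-1}[y-y_0]-V(y_0)$. It is at most $C$ on the ball of radius $4\sqrt n$ about $w_0$. It vanishes at some point within distance $\sqrt n$ of $w_0$. Let $S(t)$ be its mean on the sphere of radius $t$ about $w_0$. The Poisson formula gives $S(2\sqrt n)\ge-C$. Since $S$ is convex in $\log t$, we get $S(t)\ge-C(1+|\log t|)$ for $t\le1$. The bound on the Laplacian gives
\[
\psi(w_0)-V(y_0)\ge S(t)-CMt^2 .
\]
Taking $t=M^{-1/2}$, we obtain $\psi(w_0)\ge\max\psi-CT-C\log M$.
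\end{proof}

\section{Estimates on the energy}\label{sec energy}
\subsection{The averaged metric}
\begin{proof}[Proof of Theorem \ref{thm energy}]
Every translate of $\omega$ has the same volume form as $\omega$. So $\tr_\omega\bar\omega\ge2n$ pointwise, by the arithmetic-geometric mean inequality.

Write $\bar\omega=\omega+dd^c\varphi$ with $\bar\varphi=0$. By \eqref{eq rough} and Lemma \ref{lem osc}, we have $\varphi\le Ca(T-h)+C_X$. Put $G=C_1h-\sum K_l$. By Lemma \ref{lem theta}(i) and $h\le C_X$, there is a constant $C_2\le C$ such that $\varphi+C_2a\,\pi^*G$ is bounded above on $X^\circ$. By Lemma \ref{lem theta}(iii),
\[
\tr_\omega dd^c(\varphi+C_2a\,\pi^*G)+Ca\tr_\omega\pi^*\FS\ \ge\ \tr_\omega\bar\omega-2n\ \ge\ 0
\]
on $X^\circ$. The set $X\setminus X^\circ$ is analytic, hence polar. So the function extends to $X$, and the left-hand side becomes a nonnegative measure on $X$. By \eqref{eq A}, its total mass is $Cna/A$. Therefore
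\begin{equation}\label{eq main est}
\int_{X^\circ}(\tr_\omega\bar\omega-2n)\,d\mu\le C\frac aA=C|e|^2 .
\end{equation}
Since $a/A\asymp(\vol F/\vol B)^{1/n}$, this is the assertion.
\end{proof}

The constant $C_X$ was used only to remove the singularities. This is why \eqref{eq main est} is uniform.

Let $\sigma_1,\dots,\sigma_{2n}$ be the eigenvalues of $\bar\omega$ with respect to $\omega$, and put
\[
\Xi:=\Big(\sum_j(\sigma_j+\sigma_j^{-1}-2)\Big)^{1/2}.
\]
The mean of $\tr_{\bar\omega}\omega$ on each fiber is $2n$. Hence
\begin{equation}\label{eq Xi}
\int\Xi^2d\mu\le C|e|^2,\qquad\sigma_j^{\pm1/2}\le1+\Xi,\qquad |(g-\bar g)(w,w')|\le\Xi\,|w|_g|w'|_{\bar g}.
\end{equation}
The last inequality also holds for $\omega-\bar\omega$, and for the dual metrics on covectors.

\subsection{Averages of harmonic forms}
The proof of the next result follows the Hodge index argument for N\'eron--Tate heights; compare \cite{Mor}.

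\begin{prop}\label{prop contr}
Suppose that $|e|\le1$. If $\beta$ is the harmonic representative of $\alpha\in L_\R$, then
\[
\int_{X^\circ}\max_{|v|_B=1}|\iota_{\xi_v}\bar\beta|_g^2\,d\mu\le C\|\alpha\|^2 .
\]
\end{prop}
\begin{proof}
Write $\alpha=\sum t_i[\omega_i]+te+\alpha_0$, where $\alpha_0$ is $q$-orthogonal to $P$ and to $e$. Then $|t_i|$ and $\|\alpha_0\|$ are at most $C\|\alpha\|$. For $\omega_i$ the integrand is at most $(1+\Xi)^2$. For $e$ it vanishes, since then $\bar\beta$ is pulled back from $B^\circ$. So we may assume that $\alpha=\alpha_0$.

By Lemma \ref{lem bar}, $\bar\beta=\beta+dd^c\varphi$ vanishes on the fibers. Hence $\iota_{\xi_v}\bar\beta=\pi^*\theta(v)$ for an endomorphism $\theta$ of $T^*B^\circ$. We have to bound $\int|\theta|_B^2\,d\mu_B$. Put
\[
\mathsf b:=-\pi_*(\bar\beta^2\wedge\omega^{n-1}),\qquad\mathcal D:=\pi_*(d\varphi\wedge d^c\varphi\wedge\omega^{n-1})\ge0 .
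\]
Only the mixed components of $\bar\beta$ and the class $[\omega]|_F$ contribute to $\mathsf b$. In a unitary frame one finds that $\mathsf b\ge0$, and that $\tr_{\omega_B}\mathsf b$ is a dimensional constant times $\vol(F)|\theta|_B^2$. Substituting $\beta=\bar\beta-dd^c\varphi$ gives
\[
dd^c(-\mathcal D)=\mathsf b+\pi_*(\beta^2\wedge\omega^{n-1})\qquad\text{on }B^\circ .
\]

For large $C_X$, the currents $R_-=C_X\pi_*\omega^{n+1}$ and $R_+=R_-+\pi_*(\beta^2\wedge\omega^{n-1})$ on $\CP^n$ are closed and positive. They put no mass on $B\setminus B^\circ$. Since $-\mathcal D\le0$, the form $R_-+dd^c(-\mathcal D)=\mathsf b+R_+$ extends to a closed positive current cohomologous to $R_-$. Pairing with $\eta_j^{n-1}$ and using the Fujiki relation, we get
\[
\int_{B^\circ}\mathsf b\wedge\eta_j^{n-1}\le-A^{n-1}\int_X\alpha^2\omega^{n-1}e^{n-1}\le C|q(\alpha)|\kappa^{n-1}.
\]
Let $j\to\infty$, apply Fatou's lemma, and divide by $\vol(F)\vol(B)\asymp\kappa^n$.
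\end{proof}

\section{Collapsing with small fibers}\label{sec small}
In this section and the next, $(X_k,g_k)\to Y$ is a sequence of generic metrics with $\diam(X_k)=1$ and $\kappa\to0$. We consider the fibrations of primitive classes $e=e_k$ with
\begin{equation}\label{eq adm}
|e|\le Cm_1 .
\end{equation}
By Lemma \ref{lem short}, $|e|\to0$. So $e$ is isotropic, $a\to0$, and $\Xi\to0$ in $L^2$. We omit the index $k$ where possible.

\begin{definition}
Put $\bar T:=\int T\,d\mu_B$. The fibers are \emph{small} if $a\bar T\to0$, and \emph{long} if $a\bar T\ge c$. A \emph{cutoff} is a sequence of Lipschitz functions $\chi\colon B^\circ\to[0,1]$ with compact support such that $\int(|d\chi|_B^2+1-\chi)\,d\mu_B\to0$.
\end{definition}

Cutoffs exist: truncate $\log|s|_{\rm FS}$, where $s$ is a polynomial vanishing on $B\setminus B^\circ$, and use (R1). By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq move}
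\text{the mean of }d_g(x,v\cdot x)\text{ over }x\in F_p\text{ is at most }|v|_B .
\end{equation}

\begin{lem}\label{lem orth}
Let $\chi$ be a cutoff supported in an open set $U$. Let $\mathcal T\subset T^*B/\Lambda$ be a local system of subtori over $U$ with $\int_U\diam(\mathcal T_p)\,d\mu_B\to0$. Let $\phi$ be normalized eigenfunctions on $X_k$ with bounded eigenvalues $\lambda$. Then the component of $\nabla\phi$ tangent to the orbits of $\mathcal T$ tends to $0$ in measure.
\end{lem}
\begin{proof}
Let $\psi$ be $\phi$ minus its average under $\mathcal T$. It is bounded, and it tends to $0$ in $L^1$ by \eqref{eq move}. The action preserves $\bar g$, $\mu$ and $\chi$, so averaging is an orthogonal projection. By \eqref{eq Xi},
\[
\int\chi^2|d\psi|^2_{\bar g}=\int\chi^2\langle d\phi,d\psi\rangle_{\bar g}\le\int\chi^2\langle d\phi,d\psi\rangle_g+C\int\chi\,\Xi\,|d\psi|_{\bar g}.
\]
The first term on the right is $\lambda\int\chi^2\phi\psi-2\int\chi\psi\langle d\chi,d\phi\rangle_g$, which tends to $0$. Hence $\chi|d\psi|_{\bar g}\to0$ in $L^2$. Finally, $d\psi=d\phi$ along the orbits.
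\end{proof}

\begin{prop}\label{prop two}
Let $e,e'$ be linearly independent classes satisfying \eqref{eq adm}. If both fibrations have small fibers, then $\dim Y\le n$.
\end{prop}
\begin{proof}
The fibers of the fibration of $e$ are Lagrangian for $\omega_2$ and $\omega_3$, and so are their orthogonal complements. By Lemma \ref{lem orth}, the parallel forms with class in $P\cap e^\perp$ tend to $0$ in measure on pairs of gradients of eigenfunctions. The same holds for $P\cap e'^\perp$.

By \eqref{eq adm} and Minkowski's theorem, the angle between the lines $\R e$ and $\R e'$ is at least $c$. The projection of their isotropic span to $P$ is conformal. So the planes $P\cap e^\perp$ and $P\cap e'^\perp$ are uniformly transverse. Hence $\omega_i(\nabla\phi,\nabla\phi')\to0$ in measure for $i=1,2,3$.

Take $n+1$ eigenfunctions $\phi_j$, and let $\delta$ be the Gram determinant of their gradients. The $4n+4$ vectors $\nabla\phi_j$, $I_i\nabla\phi_j$ have Gram determinant $\delta^4+o(1)$ in measure. They are linearly dependent, so $\delta\to0$ in measure. Now apply (R2).
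\end{proof}

\begin{prop}\label{prop base}
Suppose that the fibers are small. For each $k$, let $\eta=\eta_j$ be as in Lemma \ref{lem eta}, with $j$ sufficiently large depending on $k$. Then $(\CP^n,\eta)$ converges to $Y$ in the measured sense.
\end{prop}
\begin{proof}
Fix a cutoff $\chi$. Take $j$ so large that $\eta=(1+o(1))\omega_B$ on its support, and that the normalized volume of $\eta$ is $\mu_B+o(1)$ in total variation. Both sequences of spaces are uniformly doubling. So it suffices to show that
\[
D(x,x'):=d_g(x,x')-d_\eta(\pi x,\pi x')\to0\qquad\text{in }L^1(\mu\times\mu).
\]

We have $|\pi^*v|_g=|\xi_v|_g\le(1+\Xi)|v|_B$ and $\int\tr_\omega\pi^*\eta\,d\mu=n$. Hence the operator norm of $d\pi$, from $g$ to $\eta$, satisfies $(|d\pi|-1)_+\to0$ in $L^1$. By the segment inequality on $X$, the negative part of $D$ tends to $0$ in $L^1$.

Let $\eta'$ be the quotient of the metric $\bar\omega$ on $B^\circ$. Convexity of matrix inversion gives $\eta'\ge\omega_B$. Also $\pi^*\eta'\le\bar\omega$ has rank $n$, so $\tr_\omega\pi^*\eta'\le n+C(\Xi+\Xi^2)$. It follows that $\eta'-\omega_B\to0$ in $L^1(\mu_B)$. Apply the segment inequality on $(\CP^n,\eta)$ to $|d\chi|$ and to $|\eta'-\eta|$ on the support of $\chi$. Outside a set of pairs $(p,p')$ of measure $o(1)$, the minimal $\eta$-geodesic stays in $\{\chi>1/2\}$ and has $\eta'$-length at most $d_\eta(p,p')+o(1)$.

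The $\bar g$-horizontal lifts of this geodesic form one orbit of the torus. So their mean $g$-length is at most this $\eta'$-length. Together with \eqref{eq move}, this shows that the mean of $D$ on $F_p\times F_{p'}$ is at most $\diam(F_{p'},\bar g)+o(1)$. Hence $\int D\le o(1)$, and the claim follows.
\end{proof}

\section{Collapsing to flat orbifolds}\label{sec long}
We keep the setting of Section \ref{sec small}, including \eqref{eq adm}, and pass to subsequences freely. The goal is the following.

\begin{thm}\label{thm long}
If the fibers are long, then $\rho=3$ and $Y$ is as in Theorem \ref{thm main}{\rm(iii)}.
\end{thm}

\subsection{The lattice of short loops}
Put $\varepsilon:=(a'/\bar T)^{1/2}$. Since the fibers are long, $\bar T\to\infty$ and $\varepsilon\le Ca$.

\begin{lem}\label{lem lattice}
There are a Euclidean lattice $E$ of rank $r\in\{1,\dots,n\}$, an open set $U\subset B^\circ$ supporting a cutoff $\chi$, and a local system $\Lambda^s\subset\Lambda$ over $U$, with the following properties. Each $\Lambda^s_p$ is primitive and isotropic for the polarization. Each $(\Lambda_p^s,\varepsilon^{-1}|\cdot|_B)$ is $(1+o(1))$-isometric to $E$, uniformly in $p\in U$.
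\end{lem}
\begin{proof}
By \eqref{eq TV} and \eqref{eq A}, the Laplacian of $\pi^*K_l/\bar T$ has total variation at most $C|e|^2/(a\bar T)\le C|e|^2$. By (R1) and Lemma \ref{lem theta}(i), $K_l/\bar T$ tends in $L^1$ to a constant $c_l$, and $\sum c_l>0$.

Let $s_k\to0$ so slowly that these $L^1$ errors and $|e|^2$ are $o(s_k)$. Let $U$ be the set where $|K_l/\bar T-c_l|<s_k$ for all $l$. Truncate the functions $K_l/\bar T$ at scale $s_k$. By (R1) the truncations, normalized to take values in $[0,1]$, have energy $O(|e|^2/s_k)$. Their product with any cutoff is a cutoff $\chi$ supported in $U$.

On $U$ we have $T\asymp\bar T$. By Lemma \ref{lem theta}(ii), every reduced $H/\bar T$ is within $o(1)$ of a fixed finite set of matrices. By \eqref{eq red}, we may take these to be of block form $0\oplus H'$, with $H'$ positive definite of some size $r\ge1$.

A vector $\nu'+\tau\nu\in\Lambda'$ has squared length
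\[
a'\big(H[\nu]+H^{-1}[\nu'+(\operatorname{Re}\tau)\nu]\big).
\]
By \eqref{eq red}, the length divided by $\varepsilon$ tends uniformly to infinity, unless $\nu=0$ and $\nu'$ lies in the span of the last $r$ basis vectors. On that span, $\varepsilon^{-2}|\cdot|_B^2$ is given by the inverse of a Schur complement in $H/\bar T$. It is $H'^{-1}+o(1)$, because $|H_{ij}|\le H_{ii}$.

Let $\Lambda_p^s$ be the intersection of $\Lambda_p$ with the real span of these $r$ vectors. It is isotropic. Since $\Lambda'$ has bounded index, $\Lambda^s_p$ is almost isometric to one of finitely many lattices, and all other vectors of $\Lambda_p$ are much longer than $\varepsilon$. So $\Lambda_p^s$ is independent of the choices, and it is locally constant in $p$.

The isometry class of the model lattice divides $U$ into finitely many disjoint open sets. The restriction of $\chi$ to each of them has energy $o(1)$. By the Poincar\'e inequality on $X$, one of them has measure $1-o(1)$. We replace $U$ by this set.
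\end{proof}

Let $W$ be the finite group of isometries of $E$. The almost isometric identifications $E\to\Lambda^s_p$ form a principal $W$-bundle over $U$. Let $\tilde X\to\pi^{-1}(U)$ be its pullback, with the lifted metric and measure. Each $\gamma\in E$ defines a vector field $\xi_\gamma$ on $\tilde X$ whose flow has period $1$.

Identify $(L_\R,\|\cdot\|)$ isometrically with $\R^b$, so that the $[\omega_i]$ are the first three basis vectors. Then $P=\R^3$ is independent of $k$. Put $V:=E_\R\otimes P$. For $v\in V$, define a vector field $Z(v)$ on $\tilde X$, linearly in $v$, by
\[
Z(\gamma\otimes\omega_i):=\varepsilon^{-1}I_i\xi_\gamma .
\]
It is divergence-free by \eqref{eq div}. Define $W$-invariant $2$-forms $\Pi_1,\Pi_2,\Pi_3$ on $V$ by
\[
\Pi_l(\gamma\otimes\omega_i,\gamma'\otimes\omega_j)=\operatorname{sgn}(l,i,j)\langle\gamma,\gamma'\rangle ,
\]
where the sign is $0$ if two indices agree. The forms $\omega_2,\omega_3,\bar\omega$ vanish on the pairs $(\xi_\gamma,\xi_{\gamma'})$. So \eqref{eq Xi} gives
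\begin{equation}\label{eq Z}
g(Z(v),Z(v'))\to\langle v,v'\rangle,\qquad\omega_l(Z(v),Z(v'))\to\Pi_l(v,v')\qquad\text{in }L^1(\tilde X).
\end{equation}

\subsection{Maps given by holonomy}
Let $f\in L$ have harmonic representative $\beta$. Take a Hermitian line bundle on $X$ with a connection whose Chern form is $\beta$. By Lemma \ref{lem bar}, we can change the connection over $X^\circ$ so that its Chern form is $\bar\beta$. The holonomy around the orbits of $\xi_\gamma$ is a function
\[
u_{\gamma,f}\colon\tilde X\to\R/\Z,\qquad du_{\gamma,f}=\iota_{\xi_\gamma}\bar\beta,
\]
for a suitable choice of sign. On a fiber, $\bar\beta$ is a multiple of $\bar\omega$. So the connection is flat on the orbits of $\Lambda^s_\R/\Lambda^s$, and $u_{\gamma,f}$ is additive in $\gamma$.

\begin{lem}\label{lem eigen}
Let $\gamma_i\in E$ be finitely many fixed vectors, and let $f^i=f^i_k\in L$ satisfy $\varepsilon f^i\to\alpha^i\in P$. Put
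\[
v=\sum_i\gamma_i\otimes\alpha^i,\qquad w=\exp\Big(2\pi\ii\sum_iu_{\gamma_i,f^i}\Big).
\]
Let $S$ be the function on $X$ given by $\chi$ times the sum of $w$ over the sheets of $\tilde X$. Then
\begin{equation}\label{eq dw}
\nabla w=2\pi\ii\,w\,Z(v)+o(1)\qquad\text{in }L^2(\tilde X).
\end{equation}
Moreover, up to an error $o(1)$ in $W^{1,2}$, the function $S$ is a sum of eigenfunctions whose eigenvalues tend to $\lambda:=4\pi^2|v|^2$.
\end{lem}
\begin{proof}
Since $\|\varepsilon f^i-\alpha^i\|\to0$, Proposition \ref{prop contr} and \eqref{eq Xi} give \eqref{eq dw}. In particular $S$ is bounded in $L^\infty\cap W^{1,2}$. Let $\phi$ be any sequence bounded in $L^\infty\cap W^{1,2}$. Using $\operatorname{div}Z(v)=0$ and \eqref{eq Z}, we get
\begin{align*}
\int_X\langle dS,d\phi\rangle&=2\pi\ii\int_{\tilde X}\chi w\,d\phi(Z(v))+o(1)\\
&=-2\pi\ii\int_{\tilde X}\phi\,d(\chi w)(Z(v))+o(1)=\lambda\int_XS\phi+o(1).
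\end{align*}
Take eigenfunctions for $\phi$. Since $S$ has bounded energy, it follows that $S$ is $L^2$-close to its projection on the eigenvalues near $\lambda$. Next take for $\phi$ the complex conjugate of $S$. Then $S$ and this projection have asymptotically equal energies, so they are $W^{1,2}$-close.
\end{proof}

Let $v_j$ be a reduced basis of $L$. We may assume that $\varepsilon\|v_j\|\to\ell_j\in[0,\infty]$, and that the vectors $v_j/\|v_j\|$ converge to a basis $\hat v_j$ of $\R^b$. The limits of sequences in $\varepsilon L$ form the closed subgroup
\[
\mathcal L=\bigoplus_{\ell_j=0}\R\hat v_j\ \oplus\bigoplus_{0<\ell_j<\infty}\Z\,\ell_j\hat v_j .
\]

\begin{lem}\label{lem N}
The group $\mathcal N:=\mathcal L\cap P$ is a lattice of rank $3$ in $P$.
\end{lem}
\begin{proof}
Suppose that $\mathcal N$ is not discrete. Fix $0\ne\gamma\in E$, take a very small nonzero $\alpha\in\mathcal N$, and let $w$ be the function of Lemma \ref{lem eigen} for $\gamma\otimes\alpha$. For $l=1,\dots,|W|$, the number $4\pi^2l^2|\gamma\otimes\alpha|^2$ lies strictly between $0$ and the uniform lower bound for the first nonzero eigenvalue. By Lemma \ref{lem eigen}, the sums of $w^l$ over the sheets tend to $0$ in measure. By Newton's identities, so does the product of $w$ over the sheets. This is absurd, as $|w|=1$.

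So the identity component $\mathcal L^0$ meets $P$ trivially, and therefore $\ell_{b-2}>0$. By \eqref{eq minima} and \eqref{eq adm},
\[
m_3\le C\varepsilon\kappa^{-1/2}\le Ca\kappa^{-1/2}\le C|e|\le Cm_1 .
\]
Hence $m_1\asymp m_3\asymp\varepsilon\kappa^{-1/2}$ and $\varepsilon\|v_{b+1-j}\|\asymp m_1/m_j$. Thus $\ell_{b-2},\ell_{b-1},\ell_b$ are finite and positive. All other $\ell_j$ vanish, because $m_4\ge1$ and $m_1\to0$. Therefore $\R^b=\mathcal L^0\oplus P$, and $\mathcal L/\mathcal L^0$ is a lattice in $\R^b/\mathcal L^0\cong P$.
\end{proof}

Choose $f^1,f^2,f^3\in L$ such that the $\varepsilon f^i$ converge to a basis $\alpha^i$ of $\mathcal N$. Let $\T:=\operatorname{Hom}(E\otimes\mathcal N,\R/\Z)$. This is a flat torus with tangent space $V$, on which $W$ acts. We define equivariant maps
\[
\Phi_k\colon\tilde X\to\T,\qquad\Phi_k(x)(\gamma\otimes\alpha^i)=u_{\gamma,f^i}(x).
\]
Put $O:=\T/W$.

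Let $Q$ be a $W$-invariant trigonometric polynomial on $\T$. Then $\chi\cdot Q\circ\Phi_k$ is a function on $X$. By Lemma \ref{lem eigen}, it is $W^{1,2}$-close to a sum $Q_k$ of boundedly many eigenfunctions, and
\begin{equation}\label{eq dQ}
\nabla Q_k=Z(\nabla Q\circ\Phi_k)+o(1)\qquad\text{in }L^2 .
\end{equation}
Along a diagonal subsequence, $Q_k$ converges uniformly to a function $Q_\infty$ on $Y$, and $\Delta Q_\infty=(\Delta Q)_\infty$. The map $Q\mapsto Q_\infty$ is a unital algebra homomorphism which does not increase the supremum norm. By Gelfand duality, $Q_\infty=Q\circ\Phi$ for a continuous map $\Phi\colon Y\to O$. Using Fourier series and the formula for $\Delta(Q^2)$, we get
\begin{equation}\label{eq Phi}
\Delta(Q\circ\Phi)=(\Delta Q)\circ\Phi,\qquad|d(Q\circ\Phi)|=|dQ|\circ\Phi
\end{equation}
for all smooth invariant $Q$. Nonconstant eigenfunctions have mean zero, so $\Phi$ sends the limit measure to the normalized volume of $O$.

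\subsection{The integral invariants}
\begin{prop}\label{prop rank}
We have $\rho=3$ and $r=n$.
\end{prop}
\begin{proof}
Embed $O$ in a Euclidean space by a map $\iota=(Q^1,\dots,Q^M)$ made of real invariant trigonometric polynomials. The image is compact and semialgebraic, so it is a retract of an open neighborhood. The maps $\Psi_k=(Q^1_k,\dots,Q^M_k)$ are smooth and uniformly Lipschitz, and they converge uniformly to $\iota\circ\Phi$. For large $k$, composition with the retraction gives ring homomorphisms
\[
H^*(O,\R)=(\Lambda^*V^*)^W\longrightarrow H^*(X_k,\R),\qquad\sigma\mapsto\sigma_k ,
\]
which send integral classes to integral classes.

For $\sigma$ of degree $2$, choose a closed form $\hat\sigma$ on the neighborhood which represents its pullback by the retraction. Then $\Psi_k^*\hat\sigma$ is a uniformly bounded representative of $\sigma_k$. Hence $\|\sigma_k\|\le C$. By \eqref{eq Z} and \eqref{eq dQ},
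\begin{equation}\label{eq bracket}
\omega_l(\nabla Q_k^i,\nabla Q_k^j)\to\Pi_l(\nabla Q^i,\nabla Q^j)\circ\Phi\qquad\text{strongly in }L^1 .
\end{equation}
It follows that
\[
\frac{2n\,q(\sigma_k,\omega_l)}{\kappa}=\int_X\langle\Psi_k^*\hat\sigma,\omega_l\rangle\,d\mu\ \longrightarrow\ \frac1{\vol\T}\int_\T\langle\iota^*\hat\sigma,\Pi_l\rangle=\langle\sigma,\Pi_l\rangle .
\]
So the images of $\Pi_1,\Pi_2,\Pi_3$ are linearly independent for large $k$. Since $H^2(O,\R)$ is spanned by integral classes, we get $\rho\ge3$. Hence $\rho=3$.

The form $\Pi_1$ has rank $2r$, so $\Pi_1^{r+1}=0$. By the Fujiki relation, a nonzero class in $H^2(X,\R)$ has nonzero $n$-th power. Hence $r=n$.
\end{proof}

\subsection{Flatness of the limit}
\begin{proof}[Proof of Theorem \ref{thm long}]
The tori $\Lambda_\R^s/\Lambda^s$ have dimension $n$ and diameter $O(\varepsilon)$. By Lemma \ref{lem orth} and (R2), $\dim Y\le3n=\dim O$.

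Let $O_0\subset O$ be the image of the points of $\T$ with trivial stabilizer, and put $Y_0=\Phi^{-1}(O_0)$. Fix $y_0\in Y_0$. By \eqref{eq Phi}, Euclidean coordinates on $O_0$ pull back to a map $x$ to $\R^{3n}$, defined near $y_0$, whose components are harmonic with orthonormal gradients. Consider any blow-up limit of $Y$ with base points tending to $y_0$. By (R3), it splits off $\R^{3n}$ by means of $x$, and it has dimension at most $3n$. So $x$ induces an isometry of this limit onto $\R^{3n}$.

We use this twice. First, blowing up at pairs of points tending to $y_0$, we see that for each $\delta>0$ the map $x$ is $(1+\delta)$-bi-Lipschitz on a small closed ball about $y_0$. Second, the image of this ball is a neighborhood of $x(y_0)$. Otherwise take points outside the image tending to $x(y_0)$, and blow up, sufficiently fast, at their nearest points in the image. The limit of $x$ would omit a half-space, a contradiction.

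Thus $\Phi\colon Y_0\to O_0$ is a local homeomorphism which preserves lengths. It is proper, so it is a finite Riemannian covering. Since the coordinates are harmonic, the limit measure on $Y_0$ is locally a constant multiple of the volume.

The group $W$ acts only on the first factor of $V=E_\R\otimes\R^3$. So the preimage $\Sigma\subset V$ of $O\setminus O_0$ is a locally finite union of affine subspaces of codimension at least $3$. It has zero capacity, and $V\setminus\Sigma$ is simply connected. Pulling back cutoff functions by \eqref{eq Phi}, we see that $Y\setminus Y_0$ has zero measure and zero capacity. By the Poincar\'e inequality, $Y_0$ is connected. Therefore $Y_0=(V\setminus\Sigma)/\Gamma$ for a subgroup $\Gamma$ of finite index in the crystallographic group of $O$.

The inclusion of $Y_0$ extends to a $1$-Lipschitz surjection $V/\Gamma\to Y$. Conversely, a $1$-Lipschitz function on $V/\Gamma$ defines a Sobolev function on $Y$ with gradient at most $1$, because $Y\setminus Y_0$ has zero capacity. This function is $1$-Lipschitz on $Y$ by (R3). Hence $Y=V/\Gamma$.

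It remains to prove irreducibility. Every eigenfunction of $Y$ is, locally on $Y_0$, a smooth function of $\iota\circ\Phi$. By the chain rule and the strong convergence in (R2), the convergence \eqref{eq bracket} holds for the approximations of any two eigenfunctions of $Y$. So the proof of Proposition \ref{prop rank} applies with $Y$ in place of $O$.

Let $E'\subset E_\R$ be a nonzero subspace invariant under the point group of $\Gamma$. Let $\sigma$ be the pullback of $\Pi_1$ by the orthogonal projection to $E'\otimes P$. It defines a class on $Y$ with $\langle\sigma,\Pi_1\rangle>0$ and $\sigma^{\dim E'+1}=0$. As before, this forces $\dim E'=n$.
\end{proof}

\section{Proof of the main theorem}\label{sec proof}
\begin{proof}[Proof of Theorem \ref{thm main}]
We may assume that the $g_k$ are generic. Suppose first that, along a subsequence, some primitive classes satisfying \eqref{eq adm} have long fibers. Then Theorem \ref{thm long} gives $\rho=3$ and the conclusion of (iii).

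Suppose now that all such classes have small fibers. Let $e$ be a shortest nonzero vector of $L$. By Proposition \ref{prop base}, $Y$ is the limit of $(\CP^n,\eta)$. By Lemma \ref{lem eta} and \eqref{eq A}, we have $A\le C$ and $\|e\|\ge c$.

\emph{The case $\rho\ge1$.} Then $\|e\|\le C$, so $A\asymp1$. The metrics $\eta/A$ are polarized by $\mathcal O(1)$. They have nonnegative Ricci curvature, bounded diameter and fixed volume. Hence $\dim Y=2n$ by \cite{CC}, and $Y$ is homeomorphic to a normal projective variety of dimension $n$ by \cite[Theorem 1.1]{LS}. If $\rho\ge2$, then $m_2\le Cm_1$, and Proposition \ref{prop two} gives $\dim Y\le n$. This is a contradiction. So $\rho=1$ and (ii) holds.

\emph{The case $\rho=0$.} Then $A\to0$. We change the metric, without changing the base, so as to produce a second fibration. For $s\ge1$, consider the class
\[
s[\omega_1]+\frac{\kappa(1-s^2)}{2sa}\,e .
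\]
It has square $\kappa$ and lies in the positive cone of $(X,I_1)$, so it is K\"ahler. Its Ricci-flat form, together with $\omega_2$ and $\omega_3$, is a hyper-K\"ahler triple. For this triple, the fibration of $e$ is still $\pi$, the metric on the base is $g_B/s$, and the norm of $e$ is $s|e|$. The genericity conditions are analytic in $s$ and hold at $s=1$. So they hold for all but countably many $s$.

Since $m_1\le C$ for every metric, $e$ does not remain a shortest vector for all $s$. Just when it ceases to be one, there is a second, independent shortest vector $e'$. Take a generic value of $s$ close to this one, and let $g'_k$ be the corresponding metric rescaled to diameter $1$. Then $e$ and $e'$ both satisfy \eqref{eq adm} for $g_k'$.

The base metrics of $g'_k$ are $t_kg_B$ for some $t_k>0$. Choose the index $j$ of $\eta$ large enough for both $g_k$ and $g'_k$. By Lemma \ref{lem eta}, $\diam(t_k\eta)\le C$. As $\diam(\eta)\to1$, we get $t_k\le C$ and $t_kA\to0$. By \eqref{eq A}, for $g'_k$ we have $\|e\|\to\infty$, while $|e|\le C$. So the sequence $g'_k$ also has $\kappa\to0$ and $\rho=0$.

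By Theorem \ref{thm long}, the fibrations of $e$ and $e'$ both have small fibers for $g_k'$. By Proposition \ref{prop two}, any limit $Y'$ of $g_k'$ has dimension at most $n$. By Proposition \ref{prop base}, $Y'$ is the limit of $(\CP^n,t_k\eta)$. Both $Y$ and $Y'$ have diameter $1$, so $t_k\to1$ and $Y'=Y$. This proves (i).
\end{proof}

\begin{rem}\label{rem ex}
Let $A_n$ be the root lattice and let $T^4$ be a flat complex torus. The generalized Kummer manifold of real dimension $4n$ is a crepant resolution of $(T^4\otimes A_n)/\mathfrak S_{n+1}$. By \cite{CT}, its Ricci-flat metrics converge to this flat orbifold as the exceptional divisor is contracted. Now let $T^4$ collapse to $T^d$ and take a diagonal sequence. For $d=1,2,3$, we obtain the limit $(T^d\otimes A_n)/\mathfrak S_{n+1}$ of dimension $dn$. So all three cases of Theorem \ref{thm main} occur for every $n$, and the bound in (i) is attained.
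\end{rem}

\end{document}
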